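\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
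\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\vep}{\varepsilon}

\begin{document}

\title{Finitely ramified $\ell$-adic Galois representations\\ and motivic families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $K$ be a number field, $G_K$ its absolute Galois group, and $\ell$ an odd prime. Write $\C_\ell$ for the completion of $\Qb_\ell$. This paper asks where the continuous representations $\rho:G_K\to\GL_n(\C_\ell)$ come from. Khare, Larsen and Ramakrishna \cite{KLR} construct transcendental $\rho$ that are infinitely ramified. They also show that a finitely ramified $\rho$ is a specialisation of a big Galois representation, that is, one over a complete Noetherian local ring. The big representations of Hida, which motivate their work, have a further property: they interpolate representations coming from geometry.

Call a representation of $G_K$ over $\Qb_\ell$ \emph{motivic} if each of its irreducible constituents is a subquotient of some $H^i(X_{\overline K},\Qb_\ell)(j)$, with $X$ smooth and projective over $K$. Let $A$ be a complete Noetherian local domain of characteristic $0$ with finite residue field of characteristic $\ell$. A \emph{motivic family} is a continuous, finitely ramified representation $G_K\to\GL_N(A)$ which is motivic at a Zariski dense set of points $A\to\Qb_\ell$.

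We prove (see Theorem \ref{main}) that \emph{every finitely ramified semisimple $\rho:G_K\to\GL_n(\C_\ell)$ is a direct summand of a specialisation of a motivic family.} There is no hypothesis on
\begin{itemize}
\item the field $K$ or the dimension $n$,
\item the behaviour of $\rho$ at $\ell$ or at infinity, or its self-duality,
\item the residual representation.
\end{itemize}
The families are made from automorphic forms on definite unitary groups (see Theorem \ref{auto}). The result is related to earlier work as follows.
\begin{enumerate}
\item Fontaine and Mazur conjecture that an irreducible representation over $\Qb_\ell$ is motivic if it is finitely ramified and de Rham. Our theorem says what the first condition gives by itself. One has to use Zariski closure here, since the Sen weights of an $\ell$-adic limit of motivic representations lie in $\Z_\ell$. One also expects the extra summand to be necessary, for instance for even two-dimensional $\rho$ with open image, or in the setting of \cite{CM}.

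\item Density of automorphic points goes back to Gouv\^ea and Mazur \cite{GM}. For odd two-dimensional representations of $G_\Q$ much is now known \cite{Bo,Pan,OAI}. In higher dimension the results concern conjugate self-dual representations of CM fields. They either treat only components already known to contain an automorphic point \cite{Ch,HS}, or assume that the residual representation is automorphic and has large image \cite{All,HMS}. Scholze \cite{Sch} realises $\rho$ as a summand on a unitary group when $\rho$ occurs in the cohomology of $\GL_n$ over a CM field. The idea of realising an arbitrary \emph{residual} representation as a summand is in \cite{GHK}, and we use the version in \cite{BLGGT}.

\item The new step is Theorem \ref{join}. Under simple local conditions away from $\ell$, two congruent conjugate self-dual representations lie in one irreducible family, after a soluble base change and the addition of a single character of finite order. This takes the place of an automorphy lifting theorem. Thorne \cite{Th2} recently proved modularity for two-dimensional de Rham representations that are sufficiently close to a modular one. In our theorem a congruence modulo the maximal ideal is enough, and nothing is asked at $\ell$.
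\end{enumerate}

Sections 2 and 3 use only Galois cohomology. The automorphic results that we quote are collected as Facts in Section 4.

\section{Polarised representations and cup products}

In this section we arrange for a deformation problem to have few obstructions, and for each of them to be given to second order by a quadratic form of large rank. We use auxiliary primes at which the residual representation is trivial, as in \cite{HR}, and change local conditions by twisting, as in \cite{MR}.

Throughout, $F$ is totally real of degree $d$, $E/F$ is a CM extension, $c$ is a complex conjugation, and $\vep$ is the cyclotomic character. We write $S_\ell$ for the set of places above $\ell$, $G_v$ for a decomposition group, $G_S$ for the Galois group unramified outside $S$ and $\infty$, and $V^-$ for the $(-1)$-eigenspace of $c$. A \emph{soluble} extension is a tower of cyclic extensions. Restriction to such an extension preserves semisimplicity. There are totally real soluble extensions with prescribed Galois completions at finitely many finite places \cite[Lemma 4.1.2]{CHT}. When we extend $F$ we extend $E$ and $S$ with it.

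Let $\cG_n=\GL_n\rtimes\Z/2$, with $\Z/2$ acting by inverse transpose. A \emph{polarised} representation is a continuous homomorphism $r:G_F\to\cG_n(A)$ with $r^{-1}(\GL_n(A))=G_E$. It amounts to a representation of $G_E$ on $A^n$ with a perfect symmetric form satisfying $\langle gv,cgc\,w\rangle=\langle v,w\rangle$. The words trace, irreducible and semisimple refer to this representation of $G_E$. Orthogonal representations of $G_F$ give examples, and so do the \emph{anticyclotomic} characters of $G_E$, those with $\psi^c=\psi^{-1}$. The group $G_F$ acts on $\ad r=\mathfrak{gl}_n$, and $\dim(\ad r)^-=n(n+1)/2$.

We first need a self-dual version of \cite[Lemma 2.2]{KLR}.

\begin{lemma}\label{lattice}
Let $V$ be a valuation ring, not a field, with $2\in V^\times$ and algebraically closed fraction field. Let $\Gamma$ be a finitely generated group with an involution, and $r$ a polarised representation of $\Gamma$ over the fraction field whose characteristic polynomials lie in $V[T]$. Let $\bar r$ be a semisimple polarised representation over the residue field, with the reduced characteristic polynomials. Then $r$ has a stable self-dual lattice with reduction isomorphic to $\bar r$.
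\end{lemma}

\begin{proof}
By Shirshov's theorem $V[r(\Gamma)]$ is a finite $V$-module, so there is a stable lattice. It has an orthogonal basis $e_i$; put $a_i=\langle e_i,e_i\rangle$. The dual lattice $\bigoplus Ve_i/a_i$ is stable too. Taking the geometric mean of the two resulting bounds on each matrix entry shows that the self-dual lattice $\bigoplus Ve_i/\sqrt{a_i}$ is stable.

Choose a maximal chain $W_1\subset\dots\subset W_s$ of isotropic submodules of its reduction. Every irreducible submodule of $W_s^\perp/W_s$ is nondegenerate, so this module is semisimple. Choose a cocharacter $\gamma$ of the orthogonal group over $V$ whose reduction splits the filtration by the $W_i$ and $W_i^\perp$. Conjugate by $\gamma(t)$, where $t$ has positive valuation, small enough in terms of the matrix entries of the generators. The reduction is then replaced by its associated graded module, which is isomorphic to $\bar r$ as a module. Finally, two polarisations of one module differ by a self-adjoint automorphism. That automorphism has a square root which is a polynomial in it, so the two are isomorphic.
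\end{proof}

Omitting the form, the same proof gives lattices with semisimple reduction for representations into $\GL_n$. The representations of $G_S$ with a given residual semisimplification all factor through one topologically finitely generated quotient, so the lemma applies to them.

\begin{cor}\label{converge}
Let $r_i$ and $r$ be polarised representations of $G_S$ over $\Qb_\ell$, with $r$ semisimple and integral. If the traces of the $r_i$ converge uniformly to that of $r$, then conjugates of a subsequence converge uniformly to $r$.
\end{cor}

\begin{proof}
Apply Lemma \ref{lattice} to the ring of bounded elements in an ultrapower of $\Qb_\ell$, with $r$ in the role of $\bar r$. This gives convergence along the ultrafilter on a finite set of topological generators. A congruence on these generators holds on the whole group.
\end{proof}

\subsection{Class groups}

Our aim is to make class groups small compared with the degree. We need three simple lemmas. Write $V^*$ for the Cartier dual of $V$.

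\begin{lemma}\label{indep}
Let $L/F$ be a finite Galois extension and $V_1,\dots,V_s$ irreducible $\F_\ell[\Gal(L/F)]$-modules, not necessarily distinct. Let $H_i\subset H^1(G_F,V_i)$ be subspaces with
$$\dim H_i>\dim H^1(\Gal(L/F),V_i)+\textstyle\sum_j\dim V_j .$$
Then there are $f_i\in H_i$ such that $(f_i):G_L\to\bigoplus V_i$ is surjective.
\end{lemma}

\begin{proof}
Having chosen $f_1,\dots,f_{i-1}$, the inequality lets us choose $f_i$ nonzero on their common kernel in $G_L$. The image of that kernel is a submodule of $V_i$, so it is all of $V_i$.
\end{proof}

Suppose that $v\nmid\ell$, that $G_v$ acts trivially on $V$ and $V^*$, and that $\eta_v:G_v\to\F_\ell$ is a ramified character. We call $\eta_v\otimes V\subset H^1(G_v,V)$ the \emph{transverse} condition. It is a complement to the unramified classes, and its annihilator is $\eta_v\otimes V^*$.

\begin{lemma}\label{oneprime}
Consider a Selmer group for $V$ with the unramified condition at $v$. Suppose evaluation at $\Frob_v$ maps the dual Selmer group onto $V^*$. Then changing to the transverse condition at $v$ replaces the Selmer group by its subgroup of classes that vanish at $v$.
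\end{lemma}

\begin{proof}
By global reciprocity, a class in the new group is orthogonal at $v$ to all unramified classes. So it is both unramified and transverse there.
\end{proof}

\begin{lemma}\label{character}
Let $T\supset S_\ell$ be a finite set of places of a number field, and $m$ a power of $\ell$. Let $\chi_v:G_v\to\Z/m$ be given for $v\in T$, and let $\beta:H^1(G_T,\mu_m)\to\Z/m$ be the sum of the local pairings with them. Suppose that $v_0\notin T$ splits in the field of $m$th roots of unity, and that $\beta$ is evaluation at $\Frob_{v_0}$ under some identification $\mu_m\cong\Z/m$. Then there is a global character to $\Z/m$ with components $\chi_v$ on $T$, totally ramified at $v_0$, and unramified elsewhere.
\end{lemma}

\begin{proof}
A suitable totally ramified character at $v_0$ contributes $-\beta$. Now use the Poitou--Tate sequence.
\end{proof}

Let $\Sha_S(F,V)$ be the group of classes in $H^1(G_S,V)$ that vanish at all $v\in S$.

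\begin{prop}\label{class}
Let $L/F$ be a finite Galois extension containing $\mu_\ell$ and unramified outside a finite set $S\supset S_\ell$, and let $e>0$. There are totally real soluble extensions $F'/F$ of arbitrarily large $\ell$-power degree, linearly disjoint from $L$ and with one place above each $v\in S$, such that
$$\dim\Sha_S(F',V)\le[F':F]^e$$
for all irreducible $\F_\ell[\Gal(L/F)]$-modules $V$.
\end{prop}

\begin{proof}
Let $C$ denote constants depending only on $\ell$, $\Gal(L/F)$ and $|S|$. Put $s(F)=\sum_V\dim\Sha_S(F,V)$. For each power $m>1$ of $\ell$ we construct a cyclic $F'/F$ of degree $m$, disjoint from $L$ and inert at $S$, with
$$s(F')\le C(s(F)+m).$$
Iterating this, with $m^e>C+1$, proves the proposition.

Let $Q$ be a finite set of places outside $S$ that split in $L(\mu_m)$, each with a ramified character $\eta_v$. Let $H_Q(V)\subset H^1(G_{S\cup Q},V)$ consist of the classes that vanish on $S$ and are transverse on $Q$. By the Greenberg--Wiles formula its dual Selmer group has dimension at least $\dim H_Q(V)-\dim V$. Also $\dim H^1(\Gal(L(\mu_m)/F),V)\le C$.

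By Lemma \ref{indep} and the Cebotarev theorem there is therefore a constant $C_0$ with the following property. We can find a place $v$ such that, for every $V$ with $\dim H_Q(V)>C_0$, evaluation at $\Frob_v$ is onto on the dual Selmer group and nonzero on $H_Q(V)$. Adding $v$ to $Q$ lowers each of these dimensions, by Lemma \ref{oneprime}. It raises the others by at most $\dim V$. We obtain $Q$ with $|Q|=s(F)+1$ and $\dim H_Q(V)\le C$ for all $V$.

Prescribe $\chi_v:G_v\to\Z/m$ to be unramified and surjective for $v\in S$, and to lift $\eta_v$ for $v\in Q$. As $c$ acts on $\mu_m$ by $-1$, we have $H^1(\Gal(F(\mu_m)/F),\mu_m)=0$. So Kummer theory provides a place $v_0$ as in Lemma \ref{character}. Let $\chi$ be the resulting character and $F'$ its field. It is totally ramified on $Q$, hence disjoint from $L$.

Let $V_j=V\otimes\F_\ell[u]/(u^j)$, where $g$ acts on the second factor by $(1+u)^{\chi(g)}$. Embed $V_j$ in $V_m$ by $u^{m-j}$. Let $X_j\subset H^1(G_{S\cup Q\cup\{v_0\}},V_j)$ consist of the classes whose image in the cohomology of $V_m$ vanishes on $S\cup Q$. By Shapiro's lemma,
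$$\dim\Sha_S(F',V)\le\dim X_m+|Q|\dim V .$$
Reduction modulo $u$ gives exact sequences $X_{j-1}\to X_j\to H^1(G_{S\cup Q\cup\{v_0\}},V)$. At $v\in S\cup Q$, a class in $X_j$ is the boundary of an element of $H^0(G_v,V_{m-j})$, and this space has dimension at most $\dim V$. For $v\in Q$ it is $u^{m-j-1}V$ (zero if $j=m$), and its boundary is transverse modulo $u$. The image of $X_j$ thus has dimension at most $\dim H_Q(V)+(|S|+1)\dim V$. Hence $\dim X_m\le Cm$.
\end{proof}

\subsection{Cup products}\label{cups}

Suppose that $\mu_\ell\subset E$, that $E/F$ is unramified at all finite places, and that $S\supset S_\ell$ is a finite set of places that split in $E$. Put $S'=S\setminus S_\ell$. Let $k$ be a finite field of characteristic $\ell$, let $N=n+1$ be prime to $\ell$, and fix
\begin{itemize}
\item a semisimple polarised $\bar x:G_S\to\cG_n(k)$, trivial on $G_v$ for all $v\in S$;
\item an everywhere unramified anticyclotomic $\theta:G_E\to k^\times$ of odd prime order, nontrivial on $G_v$ for all $v\in S$.
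\end{itemize}
Let $G_F$ act on $\fg=\mathfrak{sl}_N(k)$ through $\bar x\oplus\theta$. Write $\fg=\fh\oplus\fm$ for the decomposition into diagonal and off-diagonal blocks. Both summands are self-dual under the trace form.

On $G_E$ we have $\fm=\bar x\theta^{-1}\oplus\bar x^\vee\theta$, and $c$ exchanges the two terms. So $\fm$ is semisimple, and $\dim V^-=\frac12\dim V$ for each constituent $V$. Since $\ell\nmid N$, the bracket identifies $\fh$ with $\mathrm{End}(\bar x\theta^{-1})$. For $v\in S$ the group $G_v$ acts trivially on $\fh$, and $H^i(G_v,\fm)=0$ unless $v\mid\ell$ and $i=1$.

For $T_1\subset T$ let $H^i_{T_1}(G_T,V)$ be the cohomology of the complex
$$C^i(G_T,V)\oplus\bigoplus_{v\in T_1}C^{i-1}(G_v,V),\qquad
\partial(f,(e_v))=(\partial f,(f|_{G_v}-\partial e_v)).$$
By Poitou--Tate duality it is dual to $H^{3-i}_{T\setminus T_1}(G_T,V^*)$ \cite[Ch.~6]{Ne}. Put
$$\Lambda=H^1_{S_\ell}(G_S,\fh(1))=H^2_{S'}(G_S,\fh)^\vee,\qquad h=\dim_k\Lambda .$$
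An element $\lambda\in\Lambda$ is represented by a cocycle $\xi$ that vanishes on $G_v$ for $v\mid\ell$, together with elements $\lambda_v\in\fh(1)$ for $v\mid\ell$. Let $L_1$ be the finite Galois extension of $F$ cut out by $\bar x$, $\theta$ and all these cocycles.

Let $Q$ be a finite set of places outside $S$ that split in $L_1$, each with a ramified character $\eta_v$. Let $\Sel_Q\subset H^1(G_{S\cup Q},\fm)$ consist of the classes transverse on $Q$. Setting $\lambda_v=0$ for $v\in Q$ turns a representative of $\lambda$ into a functional on $H^2_{S'}(G_{S\cup Q},\fh)$. As $\fm$ has no cohomology on $S'$, cup product and bracket give a symmetric form
$$B_\lambda(a,a')=\langle\lambda,[a,a']\rangle=\pm\langle[\lambda,a],a'\rangle,\qquad a,a'\in\Sel_Q .$$
It does not depend on the representative, because $[a,a']$ vanishes on $Q$. Its value on given classes does not change when $Q$ is enlarged. If $[\xi,a]=\partial b$, then
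\begin{equation}\label{formula}
B_\lambda(a,a')=\pm\sum_{v\in S_\ell\cup Q}\big\langle b|_{G_v}-[\lambda_v,a],\,a'\big\rangle_v .
\end{equation}

The following proposition is the heart of the paper.

\begin{prop}\label{cup}
Let $s\ge1$ bound both $h$ and $\dim\Sha_S(F,\fm(1))$. Suppose that $[F_v:\Q_\ell]\ge Cs^3$ for all $v\mid\ell$, where $C$ is large enough in terms of $k$, $n$ and $|S|$. Then for every power $m>1$ of $\ell$ there are a set $Q$ as above and a character $\chi:G_E\to\Z/m$ with $\chi^c=-\chi$ such that
\begin{itemize}
\item $\chi$ is unramified outside $Q$, trivial on $S$, and equal to $\eta_v$ modulo $\ell$ on $G_v$ for $v\in Q$;
\item $\dim_k\Sel_Q=dn$;
\item $B_\lambda$ has rank at least $2h+1$ for every nonzero $\lambda\in\Lambda\otimes\bar k$.
\end{itemize}
\end{prop}

\begin{proof}
All implied constants depend only on $k$, $n$ and $|S|$. Let $t$ be a large constant times $s^3$. The sets $Q$ below will have $O(t)$ elements, and we take $C$ so large that every $[F_v:\Q_\ell]$, and hence $d$, is a large multiple of $t$.

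\smallskip
\emph{The character.} We add one place at a time, starting from $Q=\emptyset$ and $\chi=0$. Let $L_Q$ be the compositum of $L_1$, the field of $\chi$, and the extension of $E(\mu_m)$ cut out by the classes in $H^1(G_E,\mu_m)$ unramified outside $S\cup Q$. Let $v\notin S\cup Q$ split in $L_Q$. Lemma \ref{character}, with $\beta=0$, gives $\phi:G_E\to\Z/m$ which is totally ramified at one place above $v$, unramified elsewhere, and trivial on $S\cup Q$. We replace $\chi$ by $\chi+\phi-\phi^c$ and let it define $\eta_v$. The earlier characters $\eta$ do not change.

The field $L_Q$ is obtained by adjoining $\theta$ to an $\ell$-extension of the field of $\bar x$. So $\Gal(L_Q/F)$ has a normal subgroup of order prime to $\ell$ with no invariants in $\fm$ or $\fm(1)$. Hence
\begin{equation}\label{noinfl}
H^1(\Gal(L_Q/F),\fm)=H^1(\Gal(L_Q/F),\fm(1))=0 .
\end{equation}

\emph{Adding a place.} For $v\mid\ell$ let $\Delta_v=\Gal(F_v(\theta)/F_v)$. The module $F_v(\theta)^\times\otimes\F_\ell$ has a free $\F_\ell[\Delta_v]$-summand of rank $t$. Restriction to it gives surjections $H^1(G_v,V)\to V^t$, functorial in the $\F_\ell[\Delta_v]$-module $V$. Let $\Sel_Q^0$ be the kernel of
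\begin{equation}\label{loc}
\Sel_Q\longrightarrow\bigoplus_{v\mid\ell}\fm^t ,
\end{equation}
and let $\Sel_Q^\perp\subset H^1(G_{S\cup Q},\fm(1))$ be the Selmer group dual to $\Sel_Q^0$.

For a subspace $U\subset\Sel_Q$ of dimension $O(t)$, let $L_U$ be the extension of $L_Q$ cut out by $U$. Let $L'\supset L_U$ be Galois over $F$ and of bounded degree over $L_U$, and let $g\in\Gal(L'/L_U)$. Let $V$ be an irreducible summand of $\fm$ over $\F_\ell$. By (\ref{noinfl}), $H^1(\Gal(L'/F),V)$ has dimension $O(t)$. By the Euler characteristic formula, $\Sel_Q^0\cap H^1(G_S,V)$ has dimension at least $d/2-O(t)$. So Lemma \ref{indep} gives a place $v$ whose Frobenius is $g$ on $L'$, and for which evaluation maps $\Sel_Q^0$ onto $\fm$. We only ever add such places. Then $U\subset\Sel_{Q\cup\{v\}}$, and by Lemma \ref{oneprime} the group $\Sel^\perp_{Q\cup\{v\}}$ consists of the classes of $\Sel_Q^\perp$ that vanish at $v$.

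\smallskip
\emph{Killing the dual Selmer group.} We have $\dim\Sel^\perp_\emptyset\le s+O(t)$. By (\ref{noinfl}) a nonzero class remains nonzero on $G_{L_Q}$. So after adding $O(t)$ places we have $\Sel_Q^\perp=0$, and this persists. From now on $\dim\Sel_Q=dn$ by the Greenberg--Wiles formula, and (\ref{loc}) is onto. In particular:
\begin{itemize}
\item[$(*)$] if $v\mid\ell$ and $\varphi$ is a nonzero $\F_\ell[\Delta_v]$-linear map out of $\fm$, then $a\mapsto\varphi(a|_{G_v})$ has rank at least $t$ on $\Sel_Q$.
\end{itemize}

\emph{Making one cup product nonzero.} Let $0\ne\lambda\in\Lambda$. Let $U,H\subset\Sel_Q$ be subspaces such that $\dim U+\mathrm{codim}\,H$ is at most a small constant times $t$. We claim that there is $a\in H$ such that $B_\lambda(a,\Sel_Q)\neq0$, possibly after adding one place at which $U$ and $a$ vanish.

Choose the representative of $\lambda$ so that $\xi=0$ if the class of $\xi$ is zero. We may suppose $B_\lambda(H,\Sel_Q)=0$. For $a\in H$ the functional $[\lambda,a]$ then kills $\Sel_Q$, so by duality it comes from transverse classes on $Q$. In other words there is a cochain $b$ on $G_{S\cup Q}$ such that
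\begin{itemize}
\item $\partial b=[\xi,a]$,
\item $b|_{G_v}-[\lambda_v,a]$ is a coboundary for $v\mid\ell$,
\item $b|_{G_v}$ is transverse for $v\in Q$.
\end{itemize}
The pair $(b,a)$ is a cocycle in the module $W=\fm(1)\oplus\fm$ with action $g(w',w)=(gw'-[\xi(g),gw],\,gw)$. The group $G_{L_U}$ acts trivially on $W$.

Suppose that for some $a\in H$ there is $g\in G_{L_U}$ with $a(g)=0$ and $b(g)\ne0$. Add a place $v$ whose Frobenius is $g$ on the extension of $L_U$ cut out by $(b,a)$. By (\ref{formula}), $B_\lambda(a,a')=\pm\langle b,a'\rangle_v$ for $a'\in\Sel_{Q\cup\{v\}}$. The kernel of $\Sel_{Q\cup\{v\}}\to\eta_v\otimes\fm$ has codimension $\dim\fm$ in $\Sel_Q$, and the two Selmer groups have equal dimension, so this map is onto. As $b|_{G_v}$ is unramified and nonzero, the claim follows.

Suppose now that there is no such pair $(a,g)$. We derive a contradiction. If $a(G_{L_U})\ne\fm$, then $\varphi(a)$ is inflated from $\Gal(L_U/F)$ for some irreducible quotient $\varphi:\fm\to V$. The inflated classes form a space of dimension $O(\dim U)$. By $(*)$, these $a$ lie in a bounded number of subgroups of $H$ of index at least $\ell^{t/2}$. Such subgroups cannot cover $H$.

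For any other $a$, the image of $G_{L_U}$ under $(b,a)$ is an $\F_\ell[G_F]$-submodule of $W$ that maps isomorphically to $\fm$. So $W$ is split. As a $G_E$-module, $\fh$ is a direct summand of $\Hom_{\F_\ell}(\fm,\fm)$, and $\ell$ is odd. Hence the class of $\xi$ is zero, and so $\xi=0$. Now $b$ is a cocycle, and $b-\varphi(a)$ is inflated from $\Gal(L_U/F)$ for some $\varphi\in\Hom_{\F_\ell[G_F]}(\fm,\fm(1))$. For every $v\mid\ell$ the class
$$([\lambda_v,\cdot\,]-\varphi)(a|_{G_v})$$
therefore lies in a fixed space of dimension $O(\dim U)$. If $\varphi\ne[\lambda_v,\cdot\,]$ for some $v$, then $(*)$ again confines $a$ to a subgroup of index at least $\ell^{t/2}$. There are boundedly many $\varphi$, and these subgroups together with the earlier ones do not cover $H$. So some $\varphi$ equals $[\lambda_v,\cdot\,]$ for all $v\mid\ell$. As $\fh$ acts faithfully on $\fm$, the $\lambda_v$ are all equal to one $G_F$-invariant element. This means $\lambda=0$, and the claim is proved.

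\smallskip
\emph{Conclusion.} For $i=1,\dots,2h+1$ we construct subspaces $U_i,U_i'$ of dimension at most $h$ such that $B_\lambda(U_i,U_j')=0$ for $j<i$ and all $\lambda$, and such that $\lambda\mapsto B_\lambda|_{U_i\times U_i'}$ is injective. At stage $i$ we apply the claim at most $h$ times. Each time, $\lambda$ lies in the kernel of the last map, $U$ is spanned by all the classes chosen so far, and $H$ is the common orthogonal of the $U_j'$ with $j<i$. Here $\dim U\le2h(2h+1)$ and $\mathrm{codim}\,H\le h^2(2h+1)$, so the claim applies. Both properties persist over $\bar k$. For $\lambda\ne0$ they give a triangular minor of $B_\lambda$ of size $2h+1$ with nonzero diagonal.
\end{proof}

\section{Joining congruent representations}

In this section we put two congruent representations into one irreducible family. The character of Proposition \ref{cup} has values in a very ramified ring, and measured against $\zeta_m-1$ any given congruence is a deep one. We show that a neighbourhood of about that radius is irreducible, because its reduction is the intersection of the quadrics just constructed.

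We keep the hypotheses on $E/F$ and $S$ from \S\ref{cups}. Let $\cO$ be the ring of integers of a finite extension of $\Q_\ell$, with uniformiser $\varpi$ and residue field $k$. We enlarge it when necessary.

We shall use the following standard facts \cite[\S1.3]{BLGGT}. If $v\nmid\ell$ and a representation $r$ of $G_v$ is pure, then $H^2(G_v,\ad r)=0$. The space of liftings is then smooth of dimension $\dim\ad r$ at $r$, and the restriction to inertia is constant up to conjugacy near $r$.

\begin{definition}
Let $x,y:G_S\to\cG_n(\cO)$ be polarised representations, congruent modulo $\varpi$. They are \emph{linked} at $v\in S'$ if there is a representation $\rho_v:G_v\to\SL_n(\cO[[z]])$, trivial modulo $\varpi$, with $\rho_v(0)=y|_{G_v}$ and $\rho_v(\varpi)=x|_{G_v}$.
\end{definition}

To pass from $G_v$ to $\gamma G_v\gamma^{-1}$, conjugate $\rho_v$ by the linear path from $y(\gamma)$ to $x(\gamma)$. So the condition does not depend on the decomposition group, and it is preserved by extension of $F$.

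\begin{lemma}\label{quadrics}
Let $q_1,\dots,q_h$ be quadratic forms over $k$ in $M$ variables. Suppose every nontrivial $\bar k$-linear combination has rank at least $2h+1$. Then $k[[X_1,\dots,X_M]]/(q_1,\dots,q_h)$ is a domain of dimension $M-h$.
\end{lemma}

\begin{proof}
The differentials $dq_i$ are dependent only on the union of the radicals of the combinations. This union has codimension at least $(2h+1)-(h-1)=h+2$. So the zero scheme is a complete intersection that is smooth in codimension one, and it is normal. It is a cone, so it is connected and hence integral. The ring in question thus has a domain as its associated graded ring.
\end{proof}

\begin{theorem}\label{join}
Let $x,y:G_S\to\cG_n(\cO)$ be polarised, with $\ell\nmid n+1$. Suppose that
\begin{itemize}
\item $x$ and $y$ have the same reduction, which is semisimple and trivial on $G_v$ for $v\in S$;
\item $x(g)y(g)^{-1}\in\SL_n(\cO)$ for all $g$;
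\item $x$ and $y$ are linked at all $v\in S'$;
\item $y$ is pure of weight $0$ at all places not above $\ell$.
\end{itemize}
Then, after a soluble totally real extension of $F$, there are a finite set $Q$ of places outside $S$ that split in $E$, and an anticyclotomic character $\psi$ of finite order unramified outside $Q$, such that
\begin{enumerate}
\item $x\oplus\psi$ and $y\oplus\psi$ are specialisations of one polarised representation of $G_{S\cup Q}$ over a complete Noetherian local domain;
\item the off-diagonal part of $\ad(y\oplus\psi)[1/\ell]$ has trivial $H^2$ on $G_{S\cup Q}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose an odd prime $p\ne\ell$. By the Grunwald--Wang theorem there is a character $\phi$ of $G_E$ of order $p$ which, above each $v\in S$, is unramified and nontrivial at one place and trivial at the other. Put $\theta=\phi/\phi^c$. After a soluble extension in which $S$ splits, $\theta$ is everywhere unramified. We are now in the situation of \S\ref{cups}.

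Apply Proposition \ref{class} to the field cut out by $\bar x\oplus\theta$, with $e=1/4$. For an extension $V$ of $V''$ by $V'$ we have
$$\dim\Sha_S(V)\le\dim\Sha_S(V')+\dim\Sha_S(V'')+|S|\dim V''.$$
Also $h$ exceeds $\dim\Sha_S(\fh(1))$ by a bounded amount. So over $F'$ we may take $s=O([F':F]^{1/4})$, while the local degrees are at least $[F':F]$ and $|S|$ is unchanged. Replacing $F$ by a large enough $F'$, we may apply Proposition \ref{cup}.

Take $m$ so large that $u=\zeta_m-1$ satisfies $u^5\mid\varpi$. Put
$$\psi=\theta\,\zeta_m^{\chi},\qquad r_0=y\oplus\psi,\qquad D=\dim\fg+d\dim\fg^- .$$
Let $\cO'$ be the ring of integers of $\cO[1/\ell](\zeta_m)$, with uniformiser $\varpi'$ and residue field $k'$. Then $\cO'/u^5$ is a $k$-algebra, over which $x$ and $y$ both become $\bar x$.

\smallskip
\emph{A deformation ring.} Let $R$ be the complete local $\cO'$-algebra that classifies the following data: a lifting $r$ of $\bar x\oplus\theta$ to $G_{S\cup Q}$ with $rr_0^{-1}$ valued in $\SL_N$, an element $z$ of the maximal ideal, and residually trivial $g_v\in\SL_N$ for $v\in S'$, subject to
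\begin{align}
r|_{G_v}&=g_v(\rho_v(z)\oplus\psi)g_v^{-1} &&(v\in S'),\label{condS}\\
(r(\tau)-1)(r(\tau)-\psi(\tau))&=0 &&(\tau\text{ in inertia at }v\in Q).\label{condQ}
\end{align}
It has the points $P_0=(r_0,0,1)$ and $P_1=(x\oplus\psi,\varpi,1)$.

We bound its dimension at $P_0$. The liftings of $r_0$ with fixed determinant to Artinian $\cO'[1/\ell]$-algebras form a space of dimension at least $\dim Z^1-\dim H^2=D$. As $r_0$ is pure, (\ref{condQ}) holds for all of them. For the same reason, (\ref{condS}) equates two maps to a smooth space of dimension $\dim\fg$. This costs as many equations as $g_v$ has parameters. Counting $z$, we see that $R[1/\ell]$ has dimension at least $D+1$ at $P_0$.

Write $R$ as a quotient of $\cO'[[z,X]]$. Here the $X_i$ are the entries of the $g_v-1$ and of $r(\gamma)r_0(\gamma)^{-1}-1$, for $\gamma$ in a finite set of topological generators of the quotient through which all liftings factor. Substitute $X_i=u^2Y_i$, and let $R'$ be the quotient of $R\otimes_{\cO'[[z,X]]}\cO'[[z,Y]]$ by its $\ell$-power torsion. Both $P_0$ and $P_1$ are points of $R'$. The completed local ring of the generic fibre at $P_0$ has not changed, so
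\begin{equation}\label{lower}
\dim R'/\varpi'\ge D+1 .
\end{equation}
We prove (1) by showing that $R'$ is a domain.

\smallskip
\emph{The linear equations.} Over $R'$ write, modulo $u^5$,
$$r(g)=\exp(u^2f(g))\,r_0(g),\qquad g_v=\exp(-u^2e_v),$$
where $\exp(T)$ means $1+T+T^2/2$. As $R'$ is torsion-free, $f(g)$ and $e_v$ are well defined in $\mathfrak{sl}_N(R'/u^3)$. Put $\tilde f=(f,(e_v))$. The homomorphism property and (\ref{condS}) say that
\begin{equation}\label{MC}
\partial\tilde f=-\tfrac12u^2\,[\tilde f,f],\qquad\text{where }[\tilde f,f]=([f,f],([e_v,f])).
\end{equation}
Here $G_F$ acts through $r_0$. On the diagonal blocks this action is just that on $\fh\otimes_kR'/u^3$.

So $\tilde f$ is a cocycle modulo $u^2$. Let $v\in Q$, and take $\tau$ in inertia with $\psi(\tau)=1+u$. The diagonal blocks of (\ref{condQ}) give $u^3f_\fh(\tau)\equiv0 \pmod{u^4}$. Thus $f_\fh$ is unramified at $v$ modulo $u$. Next, modulo $u^2$ the group $G_v$ acts on the two off-diagonal blocks by $1\mp u\eta_v$. A cocycle modulo $u$ that lifts modulo $u^2$ has trivial cup product with $\eta_v$. Thus $f_\fm$ is transverse at $v$ modulo $u$.

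Let $Z=Z_\fh\oplus Z_\fm$ be the space of $1$-cocycles, in the complex computing $H^\bullet_{S'}(G_{S\cup Q},\fg\otimes k')$, that satisfy these conditions on $Q$. We have $\dim H^2_{S'}(G_S,\fh)=h$ and $H^3_{S'}(G_S,\fh)=0$. The Euler characteristic formula and Proposition \ref{cup} give
$$\dim Z_\fh=\dim\fh+d\dim\fh^-+h,\qquad \dim Z_\fm=\dim\fm+dn .$$
So $\dim Z=D+h$. The element $\tilde f\in Z\otimes R'/\varpi'$ defines a local homomorphism
\begin{equation}\label{onto}
k'[[Z^\vee,z]]\longrightarrow R'/\varpi' .
\end{equation}
It is surjective, because the $Y_i$ are among the values of $\tilde f$.

\smallskip
\emph{The quadratic equations.} Choose representatives for a basis of $\Lambda$. Each gives a functional on $H^2_{S'}(G_{S\cup Q},\fh)$, which we extend to a $k$-linear functional on $2$-cochains killing the coboundaries. Apply it to the $\fh$-component of (\ref{MC}), in each finite quotient of $R'/u^3$. The left side gives zero. Cancelling $u^2$, we find that the quadratic form
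$$q_\lambda(\tilde f)=\langle\lambda,[\tilde f,f]_\fh\rangle$$
lies in the kernel of (\ref{onto}). Its restriction to $Z_\fm$ is $B_\lambda(f,f)$. By Proposition \ref{cup} and Lemma \ref{quadrics}, the quotient of $k'[[Z^\vee,z]]$ by these $h$ forms is a domain of dimension $D+1$. By (\ref{lower}) it equals $R'/\varpi'$. As $\varpi'$ is not a zero divisor in the Noetherian local ring $R'$, it follows that $R'$ is a domain.

\smallskip
For (2), let $T$ be the off-diagonal part of $\ad r_0$. The argument for $f_\fm$ shows that $H^1(G_{S\cup Q},T)/\varpi'$ embeds in $\Sel_Q\otimes k'$. So $H^1(G_{S\cup Q},T)$ has rank at most $dn$. The Euler characteristic is $-dn$, so $H^2$ is torsion.
\end{proof}

\section{Automorphic points}

We recall what we need about automorphic forms, with references in parentheses. We then draw two consequences. Their proofs are due in substance to Bella\"iche and Chenevier \cite{BC} and to Hernandez and Schraen \cite{HS}. We include them because we need them with $\ell$ arbitrarily ramified in $F$. When $\mu_\ell\subset E$, we write $\vep^{1/2}$ for the square root of $\vep|_{G_E}$ with values in $1+\ell\Z_\ell$.

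\begin{definition}
We say that $E/F$ and $S$ satisfy the \emph{running hypotheses} if
\begin{itemize}
\item $E=FE_0$, where $E_0/F_0$ is a CM extension unramified at all finite places, $\mu_{4\ell}\subset E_0$, $F_0\subset F$, and $[F_0:\Q]$ and $[F:F_0]$ are even;
\item $S\supset S_\ell$ is a finite set of places that split in $E$;
\item $G_{E_0}$ has an anticyclotomic character $\nu$ with pro-$\ell$ image such that $\nu\vep^{-1/2}$ is unramified away from $\ell$ and crystalline with weights $0$ and $1$.
\end{itemize}
\end{definition}

They can be achieved by a soluble extension of any totally real field, and they persist under further extension. To obtain $\nu\vep^{-1/2}$, take an algebraic character $\kappa$ of $\Q(i)$ of type $(1,0)$ with $\kappa\kappa^c=\vep^{-1}$, remove its prime-to-$\ell$ part, and kill its conductor by base change. We assume the running hypotheses in this section.

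A polarised $r$ of dimension $N$ is \emph{automorphic} if $r|_{G_E}\cong r_\Pi\otimes\vep^{(N-1)/2}$. Here $\Pi$ is a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_N$ over $E$, unramified outside $S$, with Iwahori-fixed vectors above $\ell$. Every such $\Pi$ gives a polarised $r$ \cite[Theorem 2.1.1]{BLGGT}, which is pure of weight $0$ at all finite places \cite{Car}. We use soluble base change \cite{AC} freely.

We call an automorphic $r$ \emph{good} if, at every place above $\ell$, the representation $r_\Pi$ is crystalline and irreducible on every open subgroup, its Frobenius eigenvalues have distinct valuations, and ordering them by increasing valuation gives a non-critical refinement.

\begin{fact}\label{descent} {\rm(\cite[Th\'eor\`eme 5.4]{Lab}; \cite{CHL}; \cite[Theorem 1.7.1]{KMSW})}
Let $U$ be the unitary group in $N$ variables for $E/F$ that is compact at infinity and quasi-split at all finite places. Let $\Pi$ be regular algebraic and unramified outside $S$. Suppose it is either conjugate self-dual and cuspidal, or a sum $\Pi_1\boxplus\Pi_2$ of two such representations. In the second case suppose that the weights of $\Pi_2$ exceed those of $\Pi_1$ at every embedding in the CM type of $\nu$. Then $\Pi$ is the base change of an automorphic representation of $U$ that is spherical outside $S$.
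\end{fact}

\noindent{\bf Remark:} In the second case the multiplicity formula asks that a product of local signs be $1$. Pull back the Hermitian space and the Whittaker datum from $F_0$, and take the generic member of the packet at each finite place. Only real places then contribute. The sign at one of them depends only on the place of $F_0$ below it and on how the weights interlace. As $[F:F_0]$ is even, the product is $1$. We quote the formula as stated in \cite{KMSW}. The general classification there rests on the weighted fundamental lemma; the transfer for two cuspidal factors is treated in \cite{CHL} by the simple trace formula of \cite{Lab}, which does not use it.

\begin{fact}\label{eigen} {\rm(\cite[\S2.18]{NT1})}
An automorphic representation of $U$, spherical outside $S$ and with Iwahori-fixed vectors above $\ell$, has an accessible refinement. All refinements are accessible where it is an irreducible unramified principal series. Each accessible refinement gives a point on an eigenvariety $\cE$ with the following properties.
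\begin{itemize}
\item $\cE$ is reduced and equidimensional of dimension $dN$. It is closed in the product of a space of conjugate self-dual pseudocharacters and the space of characters of the diagonal torus at $\ell$.
\item Locally, each component of $\cE$ is finite and surjective over an open subset of weight space.
\item At a classical point, with refinement $\varphi_1,\dots,\varphi_N$ and weights $k_{\tau,1}<\dots<k_{\tau,N}$ at $v\mid\ell$, put $s_i=\mathrm{val}_v(\varphi_i)-\sum_\tau k_{\tau,i}$. The $s_i$ extend to locally constant functions.
\item A point of dominant algebraic weight whose gaps are large in terms of the $s_i$ is classical, unramified above $\ell$ and non-critical. These points accumulate at every point of algebraic weight.
\end{itemize}
\end{fact}

\begin{fact}\label{selmer} {\rm(\cite{NT2,Th1})}
If $r$ is automorphic and irreducible on every open subgroup, then $H^1_f(F,\ad r)=0$.
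\end{fact}

Suppose in addition that $r_\Pi$ is crystalline. By purity $H^2(G_v,\ad r)=0$ for $v\in S$. So $H^1(G_S,\ad r)$ embeds in $\bigoplus_{v\mid\ell}H^1(G_v,\ad r)/H^1_f$, which has dimension $dN(N+1)/2$. The Euler characteristic formula then gives
\begin{equation}\label{unob}
H^2(G_S,\ad r)=0,\qquad H^1(G_S,\ad r)\cong\bigoplus_{v\mid\ell}H^1(G_v,\ad r)/H^1_f .
\end{equation}

\begin{fact}\label{tri} {\rm(\cite[\S3.7]{BHS}; \cite[\S\S2--3]{HS})}
Let $F_v/\Q_\ell$ be any finite extension. Let $r$ be an $N$-dimensional crystalline representation of $G_v$ with distinct weights and a non-critical refinement. Suppose no ratio of two of its Frobenius eigenvalues is $1$ or the order of the residue field. Then there is a set of refinements $\mathcal R$ with the following properties. For each of them, the tangent space of the trianguline variety at the corresponding dominant point embeds in that of the space of liftings. Its image $T_{\mathcal R}$ in $H^1(G_v,\ad r)$ contains $H^1_f$ with codimension $N[F_v:\Q_\ell]$. The $T_{\mathcal R}$ span $H^1(G_v,\ad r)$.
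\end{fact}

\begin{fact}\label{potential} {\rm(\cite[Theorem 3.1.2]{BLGGT})}
Let $\bar r:G_\Q\to\mathrm{GSp}_{2g}(\overline\F_\ell)$ be continuous with multiplier $\bar\vep^{1-2g}$. Over some totally real Galois extension of $\Q$, the representation $\bar r$ (up to semisimplification) and its multiplier are the reductions of those attached to a regular algebraic, polarised, cuspidal representation of weight $0$.
\end{fact}

\begin{fact}\label{sym} {\rm(\cite{Di,NT3})}
The symmetric powers of a non-CM elliptic curve over $\Q$ are cuspidal automorphic over every totally real field.
\end{fact}

\begin{fact}\label{shin} {\rm(\cite[\S\S6--7]{Sh})}
Let $\Pi$ be regular algebraic, conjugate self-dual and cuspidal, with $N$ odd. After a finite base change and a twist by an algebraic Hecke character, the constituents of $r_\Pi$ occur in the cohomology of a power of the universal abelian scheme over a compact Shimura variety. In particular $r_\Pi$ is motivic.
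\end{fact}

Let $\cP$ be the set of semisimple polarised representations of $G_S$ over $\Qb_\ell$ whose traces are uniform limits of traces of good representations.

\begin{lemma}\label{limits}
The set $\cP$ contains $\nu$ and all automorphic representations. It is stable under direct sums and under twisting by characters in $\cP$.
\end{lemma}

\begin{proof}
Twisting by a good character preserves goodness, and $\nu$ is the limit of the good characters $\nu^{1+\ell^i}$. Let $r_1,r_2$ be good, of dimensions $n_1,n_2$. Then $r_1\oplus r_2$ is a limit of representations $r_1\nu^{j_1}\oplus r_2\nu^{j_2}$, where $j_1\equiv n_2$ and $j_2\equiv n_1$ modulo $2$, the $j_i$ tend to $0$ in $\Z_\ell$, and $j_2-j_1$ is large. These come from sums as in Fact \ref{descent}. So it is enough to approximate a point of $\cE$ of algebraic weight by good representations.

First move to a nearby classical point with very large gaps. The valuations of its Frobenius eigenvalues are far apart, so every refinement is accessible. Change the refinement at each $v\mid\ell$ to $\varphi_2,\dots,\varphi_N,\varphi_1$. Now $s_i>0$ for $i<N$ and $\sum s_i=0$. Hence $\sum_{i\in I}s_i\ne0$ for every proper nonempty set $I$ of indices.

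Move again to a nearby classical point with large gaps. A subrepresentation on an open subgroup of $G_v$ corresponds to such a set $I$. Its weights are indexed by sets $J_\tau$, and weak admissibility gives
$$\sum_{i\in I}s_i=\sum_\tau\Big(\sum_{i\in J_\tau}k_{\tau,i}-\sum_{i\in I}k_{\tau,i}\Big).$$
We can choose the weights so that every expression on the right is either zero or larger than $\sum|s_i|$ in absolute value. Then there is no such subrepresentation. The base change to $\GL_N$ is therefore cuspidal \cite[Corollaire 5.3]{Lab}, and the point is good.
\end{proof}

In particular $\cP$ contains $r_\Pi\otimes\vep^{(N-1)/2}$ when $\Pi$ is a regular algebraic isobaric sum of conjugate self-dual cuspidal representations, with the same local conditions as before. Indeed each summand is a twist of an automorphic representation by a power of $\nu$. So we need not check that base change preserves cuspidality.

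\begin{prop}\label{fern}
Let $r:G_S\to\cG_N(\cO)$ be good, and let $R^\square$ be the universal lifting ring of its reduction. Then $r$ lies on a unique irreducible component of $\mathrm{Spec}\,R^\square$, and the good points are Zariski dense in that component.
\end{prop}

\begin{proof}
By (\ref{unob}) the rigid generic fibre is smooth at $r$. Take a smooth connected affinoid neighbourhood $\mathcal U$ on which the representations are irreducible on all subgroups of $G_v$ of index at most $N$, for all $v\mid\ell$. By Clifford theory, a point of $\mathcal U$ with distinct weights is irreducible on every open subgroup of $G_v$.

Let $Y$ be the Zariski closure in $\mathcal U$ of the good points, and let $r'$ be a good point in the smooth locus of $Y$. It suffices to show that the tangent space of $Y$ at $r'$ is all of $Z^1(G_S,\ad r')$, for then $Y=\mathcal U$. It contains the coboundaries, as goodness is invariant under conjugation.

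Choose refinements $\mathcal R_v$ as in Fact \ref{tri}. As $r'$ is irreducible, the pseudocharacter on a small neighbourhood $\mathcal V$ of the corresponding point of $\cE$ is the trace of a polarised representation. This gives a map $\mathcal V\to\mathcal U$. The classical points with large gaps are good and Zariski dense in $\mathcal V$. So $\mathcal V$ maps to $Y$, and also to the trianguline varieties.

By Facts \ref{eigen} and \ref{tri}, the tangent space of $\mathcal V$ embeds in $H^1(G_S,\ad r')$. Under (\ref{unob}) its image lies in $\bigoplus_vT_{\mathcal R_v}/H^1_f$. That space has dimension $dN=\dim\mathcal V$, so it equals the image. As the $\mathcal R_v$ vary, these spaces span $H^1(G_S,\ad r')$.
\end{proof}

\section{Motivic families}

We now enlarge a given $\rho$ until it is congruent to a member of $\cP$ and linked to it, and apply Theorem \ref{join}. Let $\langle\vep\rangle$ be the pro-$\ell$ part of $\vep$, and put
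$$\Sigma_i=\langle\vep\rangle^{(i-1)/2}\oplus\langle\vep\rangle^{(i-3)/2}\oplus\dots\oplus\langle\vep\rangle^{(1-i)/2}.$$
This is an orthogonal representation of $G_\Q$ with trivial reduction.

\begin{lemma}\label{link}
Let $v\nmid\ell$ with $\mu_\ell\subset F_v$, and let $x,y:G_v\to\SL_n(\cO)$ be trivial modulo $\varpi$. Suppose that $x[1/\ell]=x'\oplus\Sigma_{i_1}\oplus\dots\oplus\Sigma_{i_t}$. Suppose also that the Jordan blocks of the monodromy of $y$ are those of $x'$ together with blocks of sizes $i_1,\dots,i_t$. Then on some open subgroup of $G_v$, and after enlarging $\cO$, there is a representation $\rho_v$ as in the definition of linked.
\end{lemma}

\begin{proof}
The maximal pro-$\ell$ quotient of $G_v$ is an $\ell$-adic Lie group. Its Lie algebra has a basis $X,M$, where $M$ spans inertia, $d\log\vep(X)=1$ and $[X,M]=M$. Let $(X_x,M_x)$ and $(X_y,M_y)$ be the images of this basis.

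Let $M'$ be zero on $x'$ and the standard Jordan block on each $\Sigma_i$, so that $[X_x,M']=M'$. There is $g\in\SL_n$ with $M_y=g(M_x+M')g^{-1}$. Then $X_y=g(X_x+Z)g^{-1}$, where $Z$ commutes with $M_x+M'$. Let $\gamma$ be a cocharacter that centralises $X_x$ and $M_x$ and acts on $M'$ with weight one. Let $g(s)$ be a polynomial path in $\SL_n$ from $1$ to $g$. For large $j$, the conjugate by $g(s)$ of
$$\big(X_x+s^j\gamma(s)Z\gamma(s)^{-1},\ M_x+sM'\big)$$
is a polynomial family of Lie algebra homomorphisms into $\mathfrak{sl}_n$. It gives $x$ at $s=0$ and $y$ at $s=1$. Put $s=1-z/\varpi$ and exponentiate on a small enough open subgroup.
\end{proof}

\begin{theorem}\label{auto}
Let $S_0$ be a finite set of primes containing $\ell$, and let $\bar\rho:G_\Q\to\GL_m(k)$ be semisimple and unramified outside $S_0$. There is an orthogonal representation $\sigma$ of $G_\Q$ of even dimension, a sum of an Artin representation and powers of $\langle\vep\rangle^{1/2}$, with the following property.

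For every lifting $\rho$ of $\bar\rho$ to $\overline\Z_\ell$ unramified outside $S_0$, there are $E/F$ and $S$ satisfying the running hypotheses, and an anticyclotomic character $\psi$ of finite order, such that the polarised representation
$$\rho\oplus\rho^\vee\oplus\sigma\oplus\psi$$
of $G_S$ lies on an irreducible component of its universal lifting ring in which the good automorphic points are Zariski dense.
\end{theorem}

\begin{proof}
We proceed in steps.
\begin{itemize}
\item Choose a non-CM elliptic curve $\mathcal A/\Q$ with multiplicative reduction at the primes of $S_0$. Put
$$P=\bigoplus_{i=1}^m\big(\Sym^{i-1}H^1(\mathcal A)\otimes\langle\vep\rangle^{(i-1)/2}\big)^{\oplus m}.$$
Let $\alpha$ be a multiple of the regular representation of $\Gal(\Q(\mathcal A[\ell])/\Q)$, on a lattice with semisimple reduction. Take it so large that $\bar\alpha=\bar P^{\rm ss}\oplus W_0$ for some $W_0$. Put $W=\bar\rho\oplus W_0$ and $n_0=2m+2\dim\alpha$.

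\item Put
$$\sigma=\alpha\oplus\alpha^\vee\oplus\bigoplus_{i=2}^{n_0}\Sigma_i^{\oplus n_0}\oplus1^{\oplus b},\qquad x=\rho\oplus\rho^\vee\oplus\sigma .$$
Choose $b$ so that $n=\dim x$ is even and $n\equiv1\pmod\ell$. Then $x$ is orthogonal, with trivial determinant and semisimple reduction.

\item Apply Fact \ref{potential} to $W\oplus W^\vee\bar\vep^{1-2\dim W}$, obtaining $\Pi$ over a Galois field $F_1$. Its multiplier differs from a power of $\vep$ by a character of $\ell$-power order, which a cyclic totally real extension kills. By Fact \ref{sym} the symmetric powers of $\mathcal A$ are automorphic over $F_1$.

Choose $F$ soluble over $F_1$, with $E$ and $S$, satisfying the running hypotheses. We can arrange that $S$ contains the places above $S_0$, that $\Pi$ and $\mathcal A$ are semistable and unramified outside $S$, and that $\bar x$ is trivial on $S$. As $G_E$ is subnormal in $G_\Q$, the representation $\bar x$ remains semisimple. By Lemma \ref{limits},
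$$y_0=\big(r_\Pi\otimes\vep^{\dim W-1/2}\big)\oplus P\oplus P\oplus1^{\oplus(n-n_0)}$$
lies in $\cP$. It is pure of weight $0$. Since $\bar\vep$ is trivial on $G_E$, its semisimplified reduction is $\bar x$.

\item By Corollary \ref{converge}, $y_0$ is a uniform limit of good representations. As $y_0$ is pure, one of these, say $y_1$, has the same semisimplified reduction as $y_0$ and the same monodromy at all $v\in S'$. The character $\det y_1$ is good and has pro-$\ell$ image, and $\ell\nmid n$. So
$$y=y_1\otimes(\det y_1)^{-1/n}$$
is defined and lies in $\cP$. It is pure of weight $0$ away from $\ell$ and has trivial determinant. By Lemma \ref{lattice} we may assume that $y\equiv x\pmod\varpi$. After conjugating $y$ by a scalar congruent to $1$, we also have $x(c)y(c)^{-1}\in\SL_n$.

\item Let $v\in S'$. The nontrivial Jordan blocks of the monodromy of $x$ come from $\rho\oplus\rho^\vee$. There are none unless $v$ lies above $S_0$, and in that case they occur among the blocks of $P\oplus P$. The remaining nontrivial blocks of $y$ number at most $n_0$ and have size at most $n_0$. They can therefore be matched with summands $\Sigma_i$ of $x$. By Lemma \ref{link}, after a soluble extension $x$ and $y$ are linked at all $v\in S'$.

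\item Apply Theorem \ref{join}, and replace $S$ by $S\cup Q$. Over the new field $y_1$ is still automorphic and irreducible on open subgroups, and $\psi$ is good. So (\ref{unob}) applies to $\ad y=\ad y_1$ and to $\ad\psi$. With part (2) of Theorem \ref{join} this gives
$$H^2(G_S,\ad(y\oplus\psi)[1/\ell])=0 .$$
Thus $y\oplus\psi$ lies on a unique irreducible component $\mathcal Z$ of the universal lifting ring. By part (1) of Theorem \ref{join}, $\mathcal Z$ contains $x\oplus\psi$.

\item By Lemma \ref{limits}, $y\oplus\psi\in\cP$. By Corollary \ref{converge} there are good points arbitrarily close to it, and the close ones lie on $\mathcal Z$. By Proposition \ref{fern} the good points are Zariski dense in $\mathcal Z$.\qedhere
\end{itemize}
\end{proof}

We pass from $\Qb_\ell$ to $\C_\ell$ by the Baire category theorem.

\begin{theorem}\label{main}
Let $K$ be a number field, $\ell$ an odd prime, and $\rho:G_K\to\GL_n(\C_\ell)$ a continuous semisimple representation. Then $\rho$ is a direct summand of a specialisation of a motivic family if and only if it is finitely ramified.
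\end{theorem}

\begin{proof}
The condition is clearly necessary. Induction and restriction along finite extensions preserve motivic families. Moreover $\rho$ is a summand of the restriction of its induction to $G_\Q$, and a representation of $G_\Q$ is a summand of the induction of its restriction to any $G_E$. So we may take $K=\Q$, and it is enough to treat $\rho|_{G_E}$ for one number field $E$.

Choose a lattice on which $\rho$ has semisimple reduction $\bar\rho$. As in \cite[\S4]{KLR}, $\rho$ then takes values in a complete Noetherian local subring $A$ of the valuation ring of $\C_\ell$, with finite residue field $k$. Let $\sigma$ be given by Theorem \ref{auto}.

That theorem applies to $\rho_t$ for every $W(k)$-algebra map $t:A\to\Qb_\ell$. It gives a datum consisting of $E$, $S$, $\psi$, a coefficient ring $\cO'$, and a component $\mathcal Z$. There are only countably many possible data. For each of them, $\rho\oplus\rho^\vee\oplus\sigma\oplus\psi$ defines a map from $\mathrm{Spec}(A\otimes_{W(k)}\cO')$ to the spectrum of the lifting ring. The preimage of $\mathcal Z$ is closed, and so is its image in $\mathrm{Spec}\,A$. These countably many closed sets contain all the points $t$.

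One of them is the whole of $\mathrm{Spec}\,A$. Indeed $A$ is finite over some $W(k)[[T_1,\dots,T_j]]$. The image of a proper closed set lies in the zero locus of a nonzero power series, which is nowhere dense in $(\ell\Z_\ell)^j$. Countably many such sets cannot cover $(\ell\Z_\ell)^j$.

So for one datum there is a domain $A'\supset A$, finite over $A$, such that $\mathrm{Spec}\,A'$ maps to $\mathcal Z$. The inclusion of $A$ in $\C_\ell$ extends to $A'$. This gives a $\C_\ell$-point of $\mathcal Z$ at which the universal representation has $\rho|_{G_E}$ as a direct summand. The universal representation over $\mathcal Z$, with its reduced structure, has odd dimension and a dense set of automorphic points. By Fact \ref{shin} its restriction to $G_E$ is a motivic family.
\end{proof}

\noindent{\bf Remarks:} 1) The proof shows that Theorem \ref{auto} holds for liftings to the valuation ring of $\C_\ell$ as well. Thus every finitely ramified semisimple representation is, after a finite base change, a summand of a point in the Zariski closure of the automorphic forms on a definite unitary group.

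\noindent 2) The infinitely ramified example of \cite[\S3]{KLR} lies in no motivic family. By Theorem \ref{main}, infinite ramification is the only way in which a semisimple representation can fail to be a summand in one.

\noindent 3) We have not treated $\ell=2$. Nor does the theorem show that a de Rham point of a motivic family is itself motivic, which is what the Fontaine--Mazur conjecture would require.

\begin{thebibliography}{BLGGT}

\bibitem[AC]{AC} J.~Arthur, L.~Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120, 1989.

\bibitem[All]{All} P.~Allen, On automorphic points in polarized deformation rings, \emph{Amer. J. Math.} 141 (2019).

\bibitem[BC]{BC} J.~Bella\"iche, G.~Chenevier, The sign of Galois representations attached to automorphic forms for unitary groups, \emph{Compos. Math.} 147 (2011).

\bibitem[BHS]{BHS} C.~Breuil, E.~Hellmann, B.~Schraen, A local model for the trianguline variety and applications, \emph{Publ. Math. IH\'ES} 130 (2019).

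\bibitem[BLGGT]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty, R.~Taylor, Potential automorphy and change of weight, \emph{Ann. of Math.} 179 (2014).

\bibitem[B\"o]{Bo} G.~B\"ockle, On the density of modular points in universal deformation spaces, \emph{Amer. J. Math.} 123 (2001).

\bibitem[Car]{Car} A.~Caraiani, Local-global compatibility and the action of monodromy on nearby cycles, \emph{Duke Math. J.} 161 (2012); Monodromy and local-global compatibility for $l=p$, \emph{Algebra Number Theory} 8 (2014).

\bibitem[Ch]{Ch} G.~Chenevier, On the infinite fern of Galois representations of unitary type, \emph{Ann. Sci. \'ENS} 44 (2011).

\bibitem[CHL]{CHL} L.~Clozel, M.~Harris, J.-P.~Labesse, Endoscopic transfer, in \emph{On the stabilization of the trace formula}, International Press, 2011.

\bibitem[CHT]{CHT} L.~Clozel, M.~Harris, R.~Taylor, Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations, \emph{Publ. Math. IH\'ES} 108 (2008).

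\bibitem[CM]{CM} F.~Calegari, B.~Mazur, Nearly ordinary Galois deformations over arbitrary number fields, \emph{J. Inst. Math. Jussieu} 8 (2009).

\bibitem[Di]{Di} L.~Dieulefait, Automorphy of $\mathrm{Symm}^5(\GL(2))$ and base change, \emph{J. Math. Pures Appl.} 104 (2015).

\bibitem[GHK]{GHK} R.~Guralnick, M.~Harris, N.~Katz, Automorphic realization of residual Galois representations, \emph{J. Eur. Math. Soc.} 12 (2010).

\bibitem[GM]{GM} F.~Gouv\^ea, B.~Mazur, On the density of modular representations, in \emph{Computational perspectives on number theory}, AMS, 1998.

\bibitem[HMS]{HMS} E.~Hellmann, C.~Margerin, B.~Schraen, Density of automorphic points in deformation rings of polarized global Galois representations, \emph{Duke Math. J.} 171 (2022).

\bibitem[HR]{HR} S.~Hamblen, R.~Ramakrishna, Deformations of certain reducible Galois representations, II, \emph{Amer. J. Math.} 130 (2008).

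\bibitem[HS]{HS} V.~Hernandez, B.~Schraen, The infinite fern in higher dimensions, arXiv:2210.10564.

\bibitem[KLR]{KLR} C.~Khare, M.~Larsen, R.~Ramakrishna, Transcendental $\ell$-adic Galois representations, \emph{Math. Res. Lett.} 12 (2005); arXiv:math/0404254.

\bibitem[KMSW]{KMSW} T.~Kaletha, A.~M\'inguez, S.~W.~Shin, P.-J.~White, Endoscopic classification of representations: inner forms of unitary groups, arXiv:1409.3731.

\bibitem[Lab]{Lab} J.-P.~Labesse, Changement de base CM et s\'eries discr\`etes, in \emph{On the stabilization of the trace formula}, International Press, 2011.

\bibitem[MR]{MR} B.~Mazur, K.~Rubin, Ranks of twists of elliptic curves and Hilbert's tenth problem, \emph{Invent. Math.} 181 (2010).

\bibitem[Ne]{Ne} J.~Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310, 2006.

\bibitem[NT1]{NT1} J.~Newton, J.~Thorne, Symmetric power functoriality for holomorphic modular forms, \emph{Publ. Math. IH\'ES} 134 (2021).

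\bibitem[NT2]{NT2} J.~Newton, J.~Thorne, Adjoint Selmer groups of automorphic Galois representations of unitary type, \emph{J. Eur. Math. Soc.} 25 (2023).

\bibitem[NT3]{NT3} J.~Newton, J.~Thorne, Symmetric power functoriality for Hilbert modular forms, arXiv:2212.03595.

\bibitem[OAI]{OAI} OpenAI, Unrestricted pro-modularity at the prime two, preprint, 2026.

\bibitem[Pan]{Pan} L.~Pan, The Fontaine--Mazur conjecture in the residually reducible case, \emph{J. Amer. Math. Soc.} 35 (2022).

\bibitem[Sch]{Sch} P.~Scholze, On torsion in the cohomology of locally symmetric varieties, \emph{Ann. of Math.} 182 (2015).

\bibitem[Sh]{Sh} S.~W.~Shin, Galois representations arising from some compact Shimura varieties, \emph{Ann. of Math.} 173 (2011).

\bibitem[Th1]{Th1} J.~Thorne, On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations, arXiv:2207.04925.

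\bibitem[Th2]{Th2} J.~Thorne, Towards the Fontaine--Mazur conjecture for $\GL_2$, arXiv:2608.07186.

\end{thebibliography}

\end{document}
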